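\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\usepackage{enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\ev}{\mathrm{e}}
\newcommand{\od}{\mathrm{o}}
\title[Anomalous Frequencies]{Anomalous Frequencies for the Thin Obstacle Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Homogeneous solutions with new degrees of homogeneity are constructed for the thin obstacle problem in three and more dimensions, and for its fractional versions of every order $s\in(0,1)$. They give a negative answer to the question whether the admissible frequencies are always those of the planar problem. The Signorini problem in $\R^3$, for instance, has a frequency in $(3,7/2)$ and another one in $(7/2,4)$. The limiting shape of the set of large frequencies is also determined. For the Signorini problem in any dimension greater than two, the fractional parts of the frequencies in $(2k-1,2k)$ converge as $k\to\infty$ to a whole interval $[\delta_*,1]$, with $0<\delta_*<1/2$.
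\end{abstract}

\maketitle

\section{Introduction}

The local behaviour of a free boundary is governed by the scale invariant solutions of the underlying equation, which appear as limits of magnifications around a point. Sometimes the equation dictates the scaling exponent. In other problems every exponent is compatible with the symmetries, and the ones that actually occur are selected by a nonlinear eigenvalue problem. This is self-similarity of the \emph{second kind} in the terminology of Barenblatt~\cite{Bar}, and the first task of the regularity theory is then to find out what the exponents are.

A basic example is the \emph{thin obstacle problem}. For $(x,z)\in\R^N\times(0,\infty)$ and $s\in(0,1)$, put
\[
\cL u=\Delta_xu+u_{zz}+\frac{1-2s}{z}u_z,\qquad \cN u(x)=-\lim_{z\to0}z^{1-2s}u_z(x,z).
\]
The problem reads
\begin{subequations}\label{eq:top}
\begin{gather}
\cL u=0\qquad\text{for } z>0,\\
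u\geq0,\quad \cN u\geq0,\quad u\,\cN u=0\qquad\text{for } z=0.
\end{gather}
\end{subequations}
When $s=1/2$ this is the Signorini problem for harmonic functions in $\R^{N+1}$. For general $s$ it is the local form~\cite{CS} of the obstacle problem for the fractional Laplacian $(-\Delta)^s$ in $\R^N$. By the monotonicity of Almgren's frequency, the blow-up limits of a solution are homogeneous~\cite{ACS,CSS}. We call $\lambda>0$ a \emph{frequency} if~\eqref{eq:top} has a nonzero solution that is homogeneous of degree $\lambda$, and we denote the set of frequencies by $\Sigma_{N,s}$. In the plane the profile solves an ordinary differential equation, and one finds~\cite{FS}
\begin{equation}\label{eq:planar}
\Sigma_{1,s}=\{\,2k-2+2s,\ \ 2k-1+s,\ \ 2k\ :\ k=1,2,\dots\},
\end{equation}
which is the list $1,\frac32,2,3,\frac72,4,\dots$ for the Signorini problem. Adding dummy variables gives $\Sigma_{N,s}\subset\Sigma_{N+1,s}$. A well-known open problem is to describe $\Sigma_{N,s}$ for $N\geq2$, and in the first place to decide whether it contains any number outside~\eqref{eq:planar}; see~\cite{CSV,FS} and the survey~\cite{FR}. We call such a frequency \emph{anomalous}. The question also matters for the classical obstacle problem, where homogeneous solutions of the Signorini problem describe the higher order terms at singular points~\cite{FiS,FRS}.

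The earlier results known to us all restrict the possible anomalous frequencies. At a free boundary point the frequency is $1+s$ or at least $2$, by the work of Athanasopoulos, Caffarelli and Salsa~\cite{ACS} and of Caffarelli, Salsa and Silvestre~\cite{CSS}. For $s=1/2$, Colombo, Spolaor and Velichkov~\cite{CSV} proved that the even integers are isolated frequencies, and Savin and Yu~\cite{SYint} proved the same for all integers. Franceschini and Savin~\cite{FrS} excluded the whole intervals $(2k,2k+1)$, and explicit gaps for general $s$ were given by Carducci and Colombo~\cite{CC}. Focardi and Spadaro~\cite{FS} showed that the frequency belongs to the list~\eqref{eq:planar} at all free boundary points outside a set of Hausdorff dimension at most $N-2$. Closest to our construction is the study by Savin and Yu~\cite{SY72} of the solutions in $\R^3$ with frequency $7/2$ that vanish on a half-plane.

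In this paper we show that anomalous frequencies exist as soon as $N\geq2$, and that there are very many of them. The starting point has a parallel in the theory of fractional porous medium equations. Following Biler, Imbert and Karch~\cite{BIK}, Huang~\cite{Huang} used a Weber--Schafheitlin integral to evaluate the fractional Laplacian on the profiles ${}_2F_1(a,b;c;-|x|^2/R^2)$, and so reduced nonlocal equations for self-similar profiles to relations between parameters and Gamma functions. Profiles of the same form appear here, with the scale $R$ playing the role of the variable $z$. They turn~\eqref{eq:top} into a problem for a quadratic form on the sphere whose coefficients are explicit quotients of Gamma functions. A frequency is produced each time this form ceases to be positive on a cone of nonnegative functions, and the explicit coefficients allow us to locate it.

To state the results, let
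\[
\delta_-=\max\{0,2s-1\},\quad \delta_+=\min\{1,2s\},\quad I_k=(2k-1+\delta_-,\,2k-1+\delta_+).
\]
Thus $I_k=(2k-1,2k)$ for the Signorini problem. The only planar frequency in $I_k$ is its midpoint $2k-1+s$, and every frequency outside $\mathbb{Z}\cup(2s+\mathbb{Z})$ lies in some $I_k$ (Remark~\ref{rem:gap}). For all $N\geq2$ and $s\in(0,1)$ we prove the following.
\begin{enumerate}
\item For every $k\geq2$, the interval $I_k$ contains a frequency smaller than $2k-1+s$ and a frequency larger than $2k-1+s$.
\item There is a number $\delta_*=\delta_*(N,s)$ with $\delta_-<\delta_*<s$ such that
\[
(\Sigma_{N,s}\cap I_k)-(2k-1)\ \longrightarrow\ [\delta_*,\delta_+]\qquad\text{as }k\to\infty,
\]
in the Hausdorff distance.
\end{enumerate}
In particular the number of frequencies in $I_k$ tends to infinity, and no gap of fixed width around $2k-1+s$ can hold for all $k$.

The hypergeometric profiles and the reduction to the sphere are presented in Section~\ref{sec:prof}. A frequency in $I_k$ is attached to each of several symmetry classes in Section~\ref{sec:sym}. The first statement above is then proved in Section~\ref{sec:two} and the second in Section~\ref{sec:large}, with one technical lemma postponed to Appendix~\ref{app:lim}.

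%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Hypergeometric profiles and the reduced problem on the sphere}\label{sec:prof}

Solutions of~\eqref{eq:top} are understood in the usual variational sense. That is, $u$ and $\nabla u$ are square integrable with the weight $z^{1-2s}$ on bounded subsets of the half-space, the trace of $u$ on $\{z=0\}$ is nonnegative, and
\begin{equation}\label{eq:vi}
\int_{z>0}z^{1-2s}\,\nabla u\cdot\nabla\phi\geq0
\end{equation}
for every $\phi$ of the same class, with bounded support, such that $u+\phi$ has a nonnegative trace. The facts about special functions used below can be found in~\cite{AAR}.

Let $\Sp$ be the unit sphere of $\R^N$, regarded as the boundary of the upper unit hemisphere $\Sp_+\subset\R^{N+1}$. We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and the scalar product in $L^2(\Sp)$, and $f=\sum_{j\geq0}f_j$ for the expansion in spherical harmonics. Let $\cH$ be the Sobolev space $H^1(\Sp_+)$ with the weight $z^{1-2s}$. Smooth functions are dense in $\cH$, and the trace maps $\cH$ continuously into $H^s(\Sp)$. If $u=\varrho^\lambda v$ in polar coordinates, with $v\in\cH$ and $\lambda>0$, an integration by parts in $\varrho$ gives
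\[
\int_{z>0}z^{1-2s}\,\nabla u\cdot\nabla\phi=\int_0^\infty\varrho^{\lambda+N-1-2s}\,\cE_\lambda\big(v,\phi(\varrho\,\cdot)\big)\,d\varrho,
\]
where
\[
\cE_\lambda(v,w)=\int_{\Sp_+}z^{1-2s}\big(\nabla v\cdot\nabla w-\lambda(\lambda+N-2s)vw\big).
\]
Hence $u$ solves~\eqref{eq:top} if and only if
\begin{equation}\label{eq:vis}
v|_\Sp\geq0,\qquad \cE_\lambda(v,v)=0,\qquad \cE_\lambda(v,w)\geq0\ \text{ whenever }w|_\Sp\geq0.
\end{equation}
Indeed,~\eqref{eq:vis} follows from~\eqref{eq:vi} with $\phi=\pm\eta(\varrho)u$ and $\phi=\eta(\varrho)w$ for a cut-off function $0\le\eta\le1$. Conversely,~\eqref{eq:vis} gives $\cE_\lambda(v,\phi(\varrho\,\cdot))=\cE_\lambda(v,(u+\phi)(\varrho\,\cdot))\geq0$.

Let $Y$ be a homogeneous harmonic polynomial of degree $j$ in $\R^N$, and consider the profile
\begin{equation}\label{eq:prof}
U(x,z)=Y(x)\,z^{-2\alpha}\,{}_2F_1\Big(\alpha,\alpha+s;\gamma;-\frac{|x|^2}{z^2}\Big),\qquad \alpha=\frac{j-\lambda}{2},\quad\gamma=j+\frac N2 ,
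\end{equation}
which is homogeneous of degree $\lambda$. When $\alpha>0$, the factor multiplying $Y$ is proportional to
\[
|x|^{1-\gamma}z^{s}\int_0^\infty\eta^{2\alpha+s-\gamma}K_s(\eta z)J_{\gamma-1}(\eta|x|)\,d\eta .
\]
This is the modified Weber--Schafheitlin integral~\cite[p.~410]{Wat} employed in~\cite{Huang}. We also need $\alpha<0$, so we check the properties of $U$ directly. Since
\[
\cL\big(Y|x|^{2i}z^{-2\alpha-2i}\big)=4Y|x|^{2i}z^{-2\alpha-2i}\Big(\frac{i(\gamma+i-1)}{|x|^2}+\frac{(\alpha+i)(\alpha+s+i)}{z^2}\Big),
\]
the hypergeometric series gives $\cL U=0$ for $|x|<z$, and then for all $z>0$ by analyticity. The connection formula at infinity gives, for $z<|x|$,
\[
U=\Gamma(\gamma)\,Y|x|^{-2\alpha}\bigg[\frac{\Gamma(s)\,F_1}{\Gamma(\alpha+s)\Gamma(\gamma-\alpha)}+\frac{\Gamma(-s)\,F_2}{\Gamma(\alpha)\Gamma(\gamma-\alpha-s)}\Big(\frac{z}{|x|}\Big)^{2s}\bigg],
\]
where $F_1$ and $F_2$ are power series in $z^2/|x|^2$ with constant term $1$.

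Suppose that $\lambda\notin2s+\mathbb{Z}$. Then the first coefficient is not zero, and we normalize $U$ so that $U=Y$ on $\Sp$. With $c_s=2^{1-2s}\Gamma(1-s)/\Gamma(s)$ we obtain $\cN U=c_s\Lambda_j(\lambda)Y$ on $\Sp$, where
\begin{equation}\label{eq:mult}
\Lambda_j(\lambda)=4^s\,P\Big(\frac{j+\lambda+N}{2}-s\Big)P\Big(\frac{j-\lambda}{2}\Big),\qquad P(t)=\frac{\Gamma(t+s)}{\Gamma(t)}.
\end{equation}
This is the classical multiplier of $(-\Delta)^s$ on homogeneous functions (see~\cite{DKK}), continued in $\lambda$. Note that $j^{-2s}\Lambda_j(\lambda)\to1$ as $j\to\infty$, uniformly for bounded $\lambda$. The restriction $v_Y$ of the normalized profile to $\Sp_+$ belongs to $\cH$, and Green's formula reads
\begin{equation}\label{eq:green}
\cE_\lambda(v_Y,w)=c_s\Lambda_j(\lambda)\langle Y,w|_\Sp\rangle,\qquad w\in\cH .
\end{equation}
Write~\eqref{eq:green} for two exponents $\lambda$ and $\lambda'$, each time with the other profile as $w$. Subtracting and letting $\lambda'\to\lambda$, we find
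\begin{equation}\label{eq:mono}
c_s\|Y\|^2\,\Lambda_j'(\lambda)=-(2\lambda+N-2s)\int_{\Sp_+}z^{1-2s}v_Y^2<0 .
\end{equation}

The frequencies are now characterized by the form
\[
Q_\lambda(f,g)=\sum_{j\geq0}\Lambda_j(\lambda)\langle f_j,g_j\rangle,\qquad Q_\lambda(f)=Q_\lambda(f,f),\qquad f,g\in H^s(\Sp).
\]

\begin{lemma}\label{lem:red}
Let $N\geq2$, $\lambda>0$ and $\lambda\notin2s+\mathbb{Z}$.
\begin{enumerate}[(a)]
\item Each $f\in H^s(\Sp)$ is the trace of exactly one $v\in\cH$ with $\cL(\varrho^\lambda v)=0$, and $\cE_\lambda(v,w)=c_sQ_\lambda(f,w|_\Sp)$ for all $w\in\cH$.
\item The number $\lambda$ is a frequency if and only if there is a nonzero $f\geq0$ in $H^s(\Sp)$ with $Q_\lambda(f)=0$ and $Q_\lambda(f,g)\geq0$ for all $g\geq0$ in $H^s(\Sp)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The functions $v_{f_j}$ are mutually orthogonal in $\cH$. The horizontal sections of $\Sp_+$ are spheres of radius at most one, so
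\[
\int_{\Sp_+} z^{1-2s}|\nabla v_{f_j}|^2\geq j^2\int_{\Sp_+} z^{1-2s}v_{f_j}^2 .
\]
For large $j$ this and~\eqref{eq:green} give $\|v_{f_j}\|_\cH^2\leq2\cE_\lambda(v_{f_j},v_{f_j})\leq Cj^{2s}\|f_j\|^2$. Thus $v=\sum v_{f_j}$ converges in $\cH$ and has the stated properties.

For uniqueness, let $u=\varrho^\lambda v$ satisfy $\cL u=0$. Then $u$ is smooth for $z>0$, and its component along a spherical harmonic $Y$ has the form $Y(x)z^{-2\alpha}F(-|x|^2/z^2)$, where $F$ solves the hypergeometric equation and is bounded near the origin. Since $\gamma\geq1$, this component is a multiple of~\eqref{eq:prof}, and the multiple is fixed by the trace. This proves (a), and (b) follows from (a) and~\eqref{eq:vis}.
\end{proof}

It remains to record the signs of the multipliers. The first factor $P$ in~\eqref{eq:mult} is positive. The second is negative exactly when
\begin{equation}\label{eq:neg}
j+2i<\lambda<j+2i+2s\quad\text{for some integer }i\geq0,
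\end{equation}
and it vanishes only for integer $\lambda$. Now let $\lambda=2k-1+\delta\in I_k$, so that neither $\lambda$ nor $\lambda-2s$ is an integer. Then $\Lambda_j(\lambda)>0$ for $j\geq2k$. For $j\leq2k-1$, the reflection formula for the Gamma function gives
\begin{equation}\label{eq:low}
\Lambda_j(\lambda)=4^sP\Big(\frac{\lambda+j+N}{2}-s\Big)P\Big(\frac{\lambda-j}{2}+1-s\Big)\times
\begin{cases}a(\delta),&j\text{ even},\\-b(\delta),&j\text{ odd},\end{cases}
\end{equation}
with
\[
a(\delta)=\frac{\cos(\pi\delta/2)}{\cos(\pi s-\pi\delta/2)},\qquad b(\delta)=\frac{\sin(\pi\delta/2)}{\sin(\pi s-\pi\delta/2)} .
\]
For $\delta_-<\delta<\delta_+$ both angles lie in $(0,\pi/2)$. Hence $a$ is positive and strictly decreasing, $b$ is positive and strictly increasing, and
\begin{equation}\label{eq:ab}
a(s)=b(s)=1,\qquad \lim_{\delta\to\delta_-}\frac{b(\delta)}{a(\delta)}=0,\qquad\lim_{\delta\to\delta_+}\frac{b(\delta)}{a(\delta)}=\infty .
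\end{equation}

\begin{remark}\label{rem:gap}
Let $\lambda$ be a frequency outside $\mathbb{Z}\cup(2s+\mathbb{Z})$. The choice $g=1$ in Lemma~\ref{lem:red} shows that $\Lambda_0(\lambda)>0$, and $Q_\lambda(f)=0$ forces some multiplier to be negative. By~\eqref{eq:neg}, $\lambda$ lies in one of the intervals $I_k$. Gaps of this kind are due to~\cite{FrS,CC}.
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Frequencies with a prescribed symmetry}\label{sec:sym}

Write $x=(x_1,x_2,x'')$, where $x''$ is absent if $N=2$, and let $\theta$ be the polar angle of $(x_1,x_2)$. For odd $m\geq1$, let $G_m$ be the group generated by the rotation $\theta\mapsto\theta+2\pi/m$ and the map $x''\mapsto-x''$. We also let $G_0$ be the trivial group. Denote by $\cK_m$ the cone of nonnegative $G_m$-invariant functions in $H^s(\Sp)$. Given $k\geq1$, we call $m$ \emph{admissible} if $m=0$, or if $m$ is odd and $m\leq2k-1$.

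\begin{theorem}\label{thm:sym}
Let $N\geq2$, $s\in(0,1)$, $k\geq1$, and let $m$ be admissible. The function
\[
\mu(\lambda)=\min\{Q_\lambda(f):\ f\in\cK_m,\ \|f\|=1\}
\]
is strictly decreasing on $I_k$ and has a zero $\lambda_{k,m}=2k-1+\delta_{k,m}$ there. This zero is a frequency. Moreover, $\lambda_{k,0}$ is the smallest frequency in $I_k$.
\end{theorem}

\begin{proof}
Since $j^{-2s}\Lambda_j\to1$, minimizing sequences are bounded in $H^s(\Sp)$, locally uniformly in $\lambda\in I_k$. Only finitely many multipliers are negative, so $Q_\lambda$ is weakly lower semicontinuous, and the minimum is attained by the compactness of $H^s(\Sp)\subset L^2(\Sp)$. The same asymptotics show that $Q_\lambda$ depends continuously on $\lambda$ as a bounded form on $H^s(\Sp)$. Therefore $\mu$ is continuous, and it is strictly decreasing by~\eqref{eq:mono}.

A nonnegative function satisfies $\|f_j\|\leq C_j\|f\|_{L^1}=C_j'\|f_0\|$. Consequently
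\[
Q_\lambda(f)\geq\Big(\Lambda_0-C\sum_{j\text{ odd},\ j\leq2k-1}|\Lambda_j|\Big)\|f_0\|^2,\qquad f\in\cK_m .
\]
The factors $P$ in~\eqref{eq:low} stay between two positive constants on $I_k$. By~\eqref{eq:ab}, the bracket is positive near the left end of $I_k$, and so is $\mu$. Next take $Y=\operatorname{Re}(x_1+ix_2)^j$ with $j=\max\{m,1\}$. Then $1+Y\in\cK_m$, and
\[
Q_\lambda(1+Y)=\Lambda_0\|1\|^2-|\Lambda_j|\,\|Y\|^2
\]
is negative near the right end of $I_k$, again by~\eqref{eq:low} and~\eqref{eq:ab}. Hence $\mu$ has a zero.

Let $f$ be a minimizer at this zero. For $g\in\cK_m$ and $t>0$ we have $Q_\lambda(f+tg)\geq0=Q_\lambda(f)$, so $Q_\lambda(f,g)\geq0$. A general $g\geq0$ can be replaced by its average over $G_m$ without changing $Q_\lambda(f,g)$. By Lemma~\ref{lem:red}, $\lambda_{k,m}$ is a frequency. Finally, for $m=0$ the same lemma gives $\mu(\lambda)\leq0$ at every frequency $\lambda\in I_k$, so that $\lambda\geq\lambda_{k,0}$.
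\end{proof}

\begin{remark}
The trace of a solution of~\eqref{eq:top} is locally of class $C^{1,s}$. This is the optimal regularity theorem of~\cite{AC} for $s=1/2$ and of~\cite{CSS} for general $s$. Since $\lambda_{1,0}>1$ and the corresponding trace is not zero, it follows that $\lambda_{1,0}\geq1+s$. Therefore
\begin{equation}\label{eq:first}
Q_{1+s}(f)\geq0\qquad\text{for all }f\in\cK_0 .
\end{equation}
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Anomalous frequencies on both sides of \texorpdfstring{$2k-1+s$}{2k-1+s}}\label{sec:two}

Theorem~\ref{thm:sym} does not yet exclude that all the numbers $\lambda_{k,m}$ equal the planar frequency $2k-1+s$. To compare them with this value it is enough to find the sign of $\mu(2k-1+s)$. We do so for the smallest and the largest admissible $m$.

\begin{theorem}\label{thm:two}
Let $N=2$, $s\in(0,1)$ and $k\geq2$. Then
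\[
\lambda_{k,0}<2k-1+s<\lambda_{k,2k-1}.
\]
Consequently, for every $N\geq2$, the set $\Sigma_{N,s}$ contains an anomalous frequency in each of the two halves of $I_k$.
\end{theorem}

The two inequalities are proved separately. Throughout this section $N=2$ and $\ell=2k-1\geq3$.

\subsection{A frequency below $2k-1+s$}
We construct an explicit function of degree $\ell+s$ that satisfies all the conditions in~\eqref{eq:top} except $\cN u\geq0$. Let $r=(x_1^2+z^2)^{1/2}$ and $t=(r+x_1)/(2r)$. A function $r^\nu\Phi(t)$ is annihilated by $\cL$ if
\[
t(1-t)\Phi''+(1-s)(1-2t)\Phi'+\nu(\nu+1-2s)\Phi=0 .
\]
One solution is ${}_2F_1(-\nu,\nu+1-2s;1-s;1-t)$. For $\nu=i+s$ with an integer $i\geq1$, Euler's transformation turns it into $t^s$ times a polynomial, and we obtain the solutions
\[
w_i=r^{i+s}\,t^s\,{}_2F_1(-i,i+1;1-s;1-t).
\]
Near the half-line $\{x_1>0,\,z=0\}$ the function $w_i$ is smooth in $(x_1,z^2)$. Near the opposite half-line, $t=\frac{z^2}{4x_1^2}(1+O(z^2))$, and the Chu--Vandermonde identity gives
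\[
{}_2F_1(-i,i+1;1-s;1)=(-1)^iq_i,\qquad q_i=\frac{(1+s)_i}{(1-s)_i}.
\]
Therefore
\begin{equation}\label{eq:wi}
w_i|_{z=0}=(x_1)_+^{i+s},\qquad
\cN w_i=\begin{cases}0,&x_1>0,\\-2^{1-2s}s\,q_i\,x_1^i|x_1|^{-s},&x_1<0.\end{cases}
\end{equation}
These expansions also show that $w_i$ has locally finite weighted energy. The function $z^{1-2s}\partial_zw_i$ is continuous up to $z=0$, including the origin, because it is homogeneous of degree $i-s>0$.

The homogeneity of $w_i$ implies $\cL(r^2w_i)=(4i+6)w_i$. Hence, for every $\varepsilon>0$, the function
\begin{equation}\label{eq:test}
u=w_\ell+2\varepsilon x_2w_{\ell-1}+\varepsilon^2\Big(x_2^2w_{\ell-2}+\frac{w_\ell-r^2w_{\ell-2}}{2\ell-1}\Big)
\end{equation}
is homogeneous of degree $\ell+s$ and satisfies $\cL u=0$. By~\eqref{eq:wi} its trace is
\[
f=(x_1)_+^{\ell-2+s}(x_1+\varepsilon x_2)^2\geq0 ,
\]
and $\cN u=0$ for $x_1>0$. For $x_1<0$ we have, since $\ell$ is odd,
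\[
\cN u=2^{1-2s}s\,|x_1|^{\ell-2-s}\Big[\Big(q_\ell+\varepsilon^2\,\frac{q_\ell-q_{\ell-2}}{2\ell-1}\Big)x_1^2+2q_{\ell-1}x_1(\varepsilon x_2)+q_{\ell-2}(\varepsilon x_2)^2\Big].
\]
The ratio $q_i/q_{i-1}=(i+s)/(i-s)$ is strictly decreasing in $i$, so $q_{\ell-1}^2>q_\ell\, q_{\ell-2}$. For small $\varepsilon$ the quadratic form in brackets is thus indefinite, and $\cN u<0$ on some arc of $\Sp$.

Green's formula and Lemma~\ref{lem:red}(a) give $c_sQ_{\ell+s}(f,g)=\langle\cN u,g\rangle$ for all $g\in H^s(\Sp)$. In particular $Q_{\ell+s}(f)=0$, while $Q_{\ell+s}(f,g)<0$ for a smooth nonzero $g\geq0$ supported in that arc. It follows that $Q_{\ell+s}(f+\tau g)<0$ for small $\tau>0$. By Theorem~\ref{thm:sym}, $\lambda_{k,0}<\ell+s$.

\begin{remark}
For $s=1/2$, $k=2$ and $\varepsilon=1$, the trace is $(x_1)_+^{3/2}(x_1+x_2)^2$ and the bracket is $\frac{39}{5}x_1^2+10x_1x_2+3x_2^2$, which is negative at $(-3,5)$. In this case~\eqref{eq:test} lies in the linear span of the half-space solutions studied in~\cite{SY72}. The argument above exploits the members of that span which obey only one of the two sign conditions.
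\end{remark}

\subsection{A frequency above $2k-1+s$}
Here we compare the symmetric problem with~\eqref{eq:first}. For odd $m$, every $f\in\cK_m$ has the form $f(\theta)=F(m\theta)$ with $F\in\cK_0$. Put
\[
H(t)=P\Big(t+1-\frac s2\Big)=\frac{\Gamma(t+1+s/2)}{\Gamma(t+1-s/2)}.
\]
From~\eqref{eq:mult},~\eqref{eq:low} and $a(s)=b(s)=1$ we get
\begin{multline}\label{eq:comp}
\frac{Q_{m+s}(f)}{4^sH(m)}=\frac{H(m/2)^2}{H(m)}\|F_0\|^2-H(0)\|F_1\|^2\\
+\sum_{j\geq2}P\Big(\frac{(j-1)m-s}{2}\Big)\frac{H\big((j+1)m/2\big)}{H(m)}\|F_j\|^2 .
\end{multline}
We claim that all coefficients on the right are nondecreasing functions of the real variable $m\geq1$, and that the first one is strictly increasing. The integral representation of the digamma function gives
\[
\frac{H'(t)}{H(t)}=\int_0^\infty e^{-t\xi}\omega(\xi)\,d\xi,\qquad\omega(\xi)=e^{-\xi/2}\,\frac{\sinh(s\xi/2)}{\sinh(\xi/2)},
\]
where $\omega$ is positive and decreasing. Thus $H'/H$ is strictly decreasing, and $H(m/2)^2/H(m)$ is strictly increasing. Moreover
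\[
t\,\frac{H'(t)}{H(t)}=\int_0^\infty e^{-\xi}\omega(\xi/t)\,d\xi
\]
is increasing, so $H(cm)/H(m)$ is increasing in $m$ for each $c>1$. As $P$ is positive and increasing on $(0,\infty)$, the claim follows.

For $m=1$ the right side of~\eqref{eq:comp} is nonnegative by~\eqref{eq:first}. A nonzero $F\geq0$ has $F_0\neq0$, so the right side is strictly positive for $m=\ell$. By Theorem~\ref{thm:sym}, $\lambda_{k,\ell}>\ell+s$. The proof of Theorem~\ref{thm:two} is complete.

\begin{remark}
Regard one of these solutions as a function on $\R^{N+1}$ that does not depend on $x''$. Its trace is not identically zero, so every point of $\{x_1=x_2=z=0\}$ is a free boundary point with an anomalous frequency. The bound $N-2$ obtained in~\cite{FS} for the dimension of the exceptional set is therefore optimal, for all $N\geq2$ and $s\in(0,1)$.
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
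\section{The distribution of large frequencies}\label{sec:large}

Only two symmetry classes were used in the previous section. We now return to general $N\geq2$ and use all of them. For large $k$, the number $\lambda_{k,m}$ turns out to move from the smallest frequency in $I_k$ to the right end of $I_k$ without skipping any interval of fixed length.

\begin{theorem}\label{thm:large}
Let $N\geq2$ and $s\in(0,1)$. There is $\delta_*\in(\delta_-,s)$, given by~\eqref{eq:dstar} below, such that the sets
\[
D_k=\{\delta\in(\delta_-,\delta_+):\ 2k-1+\delta\in\Sigma_{N,s}\}
\]
converge to $[\delta_*,\delta_+]$ in the Hausdorff distance as $k\to\infty$.
\end{theorem}

Let $d=N-1$, $h=1/(2k)$ and $L=-\Delta_\Sp$. The eigenvalues of $h^2L$ are $t_j=h^2j(j+d-1)$. For a function $\varphi$ on $[0,\infty)$ we abbreviate $\varphi[f]=\langle\varphi(h^2L)f,f\rangle$. We denote by $f^\ev$ and $f^\od$ the even and odd parts of $f$ under $x\mapsto-x$, so that $f\geq0$ is equivalent to $|f^\od|\leq f^\ev$. Constants may depend on $N$, $s$ and the fixed values of $\delta$ under consideration, but not on $k$ or $m$.

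\subsection{The limiting quadratic form}
Fix $\delta\in(\delta_-,\delta_+)$ and put
\begin{gather*}
A(t)=(1-t)_+^s,\qquad B(t)=(t-1)_+^s,\\
\varphi^\ev=a(\delta)A+B,\qquad\varphi^\od=-b(\delta)A+B .
\end{gather*}
We use~\eqref{eq:mult} for $hj\geq1$ and~\eqref{eq:low} for $hj<1$. In both formulas the two arguments of $P$ are positive, and they equal $(j+2k)/2+O(1)$ and $|j-2k|/2+O(1)$. Since $P(t)-t^s$ is bounded on $(0,\infty)$, we get
\[
h^{2s}\Lambda_j(2k-1+\delta)=\varphi(h^2j^2)+O\big(h^s(1+hj)^s\big),
\]
with $\varphi=\varphi^\ev$ for even $j$ and $\varphi=\varphi^\od$ for odd $j$. These functions are H\"older continuous with exponent $s$, so $h^2j^2$ may be replaced by $t_j$. Consequently
\begin{equation}\label{eq:approx}
\big|h^{2s}Q_{2k-1+\delta}(f)-M_\delta(f)\big|\leq Ch^s\big(\|f\|^2+B[f]\big),
\end{equation}
where
\[
M_\delta(f)=\varphi^\ev[f^\ev]+\varphi^\od[f^\od]=a(\delta)A[f^\ev]-b(\delta)A[f^\od]+B[f].
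\]
Define
\[
E_{h,m}(\delta)=\inf\{M_\delta(f):\ f\in\cK_m,\ \|f\|\leq1\}\leq0 .
\]
The flat analogue of this quantity is
\begin{equation}\label{eq:flat}
E(\delta)=\inf\int_{\R^d}\big(g^\ev\,\varphi^\ev(-\Delta)g^\ev+g^\od\,\varphi^\od(-\Delta)g^\od\big)\leq0.
\end{equation}
Here the infimum is taken over all pairs $g^\ev,g^\od\in H^s(\R^d)$ with $|g^\od|\leq g^\ev$ and $\int(|g^\ev|^2+|g^\od|^2)\leq1$; no parity is imposed on them. The function $E$ is continuous and nonincreasing, by the properties of $a$ and $b$. The following lemma is proved in Appendix~\ref{app:lim}.

\begin{lemma}\label{lem:lim}
Let $\delta\in(\delta_-,\delta_+)$.
\begin{enumerate}[(a)]
\item As the odd integer $m$ tends to infinity, $E_{h,m+2}(\delta)-E_{h,m}(\delta)\to0$ uniformly in $h$.
\item If $m$ is fixed, zero or odd, then $E_{h,m}(\delta)\to E(\delta)$ as $h\to0$.
\end{enumerate}
\end{lemma}

We next check that $E(s)<0$. Take a Schwartz function $w\geq0$ on $\R^d$ with $w(0)=1$ and compactly supported Fourier transform. Let $W(y)=y_1^4w(y)$ and $g_1(y)=W(\eta y)$. For small $\eta>0$ we have $B(-\Delta)g_1=0$, and the expansion of $(1-\eta^2|\xi|^2)^s$ gives
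\begin{align*}
\big(A(-\Delta)g_1\big)(0)&=W(0)+s\eta^2\Delta W(0)+\frac{s(s-1)}{2}\eta^4\Delta^2W(0)+O(\eta^6)\\
&=-12s(1-s)\eta^4+O(\eta^6)<0 .
\end{align*}
Choose a smooth nonzero $g_2\geq0$ with compact support in the set where $A(-\Delta)g_1<0$. For $\delta=s$, $g^\ev=g_1+\tau g_2$ and $g^\od=g_1-\tau g_2$, the integral in~\eqref{eq:flat} equals
\[
4\tau\int g_2\,A(-\Delta)g_1+2\tau^2\int g_2\,B(-\Delta)g_2 ,
\]
which is negative for small $\tau>0$. Hence $E(s)<0$, and by continuity
\begin{equation}\label{eq:dstar}
\delta_*:=\inf\{\delta\in(\delta_-,\delta_+):\ E(\delta)<0\}<s .
\end{equation}

\subsection{From the limiting form to the frequencies}
Both $A$ and $B$ vanish at $t=1$, so the error in~\eqref{eq:approx} could dominate for functions with spectrum close to that value. The next lemma shows that this does not happen for nonnegative functions. It is a variant on the sphere of the classical majorant principles of Wiener and Montgomery for Fourier series with nonnegative coefficients.

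\begin{lemma}\label{lem:coer}
There is $C_0=C_0(N)$ such that, for all $h$ and all $f\in\cK_0$,
\[
A[f^\od]\leq C_0A[f^\ev],\qquad\|f\|^2\leq C_0A[f^\ev]+B[f].
\]
\end{lemma}

\begin{proof}
Let $p(T)=\langle e^{-Th^2L}f,f\rangle$. The Li--Yau inequality~\cite{LY} implies that $T^{d/2}v(\cdot,T)$ is nondecreasing in $T$ for every positive solution $v$ of the heat equation on a closed $d$-dimensional manifold with nonnegative Ricci curvature. Hence $p(1)\leq T^{d/2}p(T)$ for $T\geq1$. Since the heat kernel is positive and $|f^\od|\leq f^\ev$, we also have $p(T)\leq2\langle e^{-Th^2L}f^\ev,f^\ev\rangle$. Considering $t\leq1/2$ and $t\geq1/2$ separately, we see that $e^{-Tt}\leq2A(t)+e^{-(T-1)/2}e^{-t}$. Altogether,
\[
p(1)\leq2T^{d/2}\big(2A[f^\ev]+e^{-(T-1)/2}p(1)\big).
\]
A large value of $T$, depending only on $d$, gives $p(1)\leq CA[f^\ev]$. Both claims follow, because $A(t)\leq e^{1-t}$ and $1\leq e^{2-t}+B(t)$.
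\end{proof}

\begin{lemma}\label{lem:dict}
Let $\delta_-<\delta<\delta'<\delta_+$. There are $c,C>0$ such that the following holds for all large $k$ and all admissible $m$.
\begin{enumerate}[(a)]
\item If $\delta_{k,m}\leq\delta$, then $E_{h,m}(\delta')\leq-c$.
\item If $\delta_{k,m}\geq\delta'$, then $E_{h,m}(\delta')\geq-Ch^s$.
\item If $m=2k-1$, or if $a(\delta)>C_0b(\delta)$, then $\delta_{k,m}>\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $\delta_{k,m}\leq\delta$. By Theorem~\ref{thm:sym} there is $f\in\cK_m$ with $\|f\|=1$ and $Q_{2k-1+\delta}(f)\leq0$. For small $h$, the estimate~\eqref{eq:approx} shows first that $B[f]\leq C$, and then that $M_\delta(f)\leq Ch^s$. That is,
\begin{equation}\label{eq:balance}
a(\delta)A[f^\ev]+B[f]\leq b(\delta)A[f^\od]+Ch^s .
\end{equation}
By Lemma~\ref{lem:coer} the left side is bounded below by a positive constant. So for small $h$,
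\begin{equation}\label{eq:oddmass}
A[f^\od]\geq c_1>0 .
\end{equation}
Since $a$ decreases, $M_{\delta'}(f)\leq M_\delta(f)-(b(\delta')-b(\delta))c_1$, which proves (a).

For (c) we show that~\eqref{eq:oddmass} is impossible in either case. From~\eqref{eq:balance} and Lemma~\ref{lem:coer} we get $(a(\delta)/C_0-b(\delta))A[f^\od]\leq Ch^s$, which settles the second case. In the first case, $f^\od$ is $G_m$-invariant and changes sign under $\theta\mapsto\theta+\pi$. Its Fourier modes in $\theta$ are thus odd multiples of $m$, and it contains only spherical harmonics of degree $j\geq m=2k-1$. For these $t_j\geq(1-h)^2$, so that $A[f^\od]\leq(2h)^s$.

Finally, under the assumption of (b), $Q_{2k-1+\delta'}$ is nonnegative on $\cK_m$. If $f\in\cK_m$, $\|f\|\leq1$ and $M_{\delta'}(f)\leq0$, then $B[f]\leq b(\delta')$, and~\eqref{eq:approx} gives $M_{\delta'}(f)\geq-Ch^s$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:large}}
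First fix $m$. If $\delta'>\delta_*$, then $E_{h,m}(\delta')\to E(\delta')<0$ by Lemma~\ref{lem:lim}(b), and Lemma~\ref{lem:dict}(b) gives $\delta_{k,m}<\delta'$ for large $k$. On the other hand, $a(\delta)>C_0b(\delta)$ for $\delta$ close to $\delta_-$, by~\eqref{eq:ab}. Lemma~\ref{lem:dict}(c) therefore shows that $\delta_*>\delta_-$. If $\delta_-<\delta<\delta'<\delta_*$, then $E_{h,m}(\delta')\to0$, and Lemma~\ref{lem:dict}(a) gives $\delta_{k,m}>\delta$ for large $k$. We conclude that
\begin{equation}\label{eq:fixedm}
\lim_{k\to\infty}\delta_{k,m}=\delta_*\qquad\text{for each fixed }m .
\end{equation}
In particular $\min D_k=\delta_{k,0}\to\delta_*$.

It remains to show that every interval $(\delta,\delta')$ with $\delta_*<\delta<\delta'<\delta_+$ meets $D_k$ for all large $k$. Let $c$ be as in Lemma~\ref{lem:dict}. By Lemma~\ref{lem:lim}(a) there is an odd $m_0$ such that
\[
|E_{h,m+2}(\delta')-E_{h,m}(\delta')|\leq c/2\qquad\text{for all odd }m\geq m_0\text{ and all }h .
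\]
For large $k$ we have $\delta_{k,m_0}\leq\delta<\delta_{k,2k-1}$, by~\eqref{eq:fixedm} and Lemma~\ref{lem:dict}(c). Hence there is an odd $m$ with $m_0\leq m\leq2k-3$ and
\[
\delta_{k,m}\leq\delta<\delta_{k,m+2}.
\]
Lemma~\ref{lem:dict}(a) gives $E_{h,m}(\delta')\leq-c$, and so $E_{h,m+2}(\delta')\leq-c/2$. Once $Ch^s<c/2$, Lemma~\ref{lem:dict}(b) implies $\delta_{k,m+2}<\delta'$. Thus $\delta_{k,m+2}\in D_k\cap(\delta,\delta')$, and the theorem is proved.\qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Conclusion}

The planar list~\eqref{eq:planar} is incomplete in every higher dimension and for every order $s$. For the Signorini problem new frequencies appear already in $(3,4)$, the first interval left open by the known gap theorems. Far out, the frequencies approximate the periodic set formed by the odd integers and the intervals $[2k-1+\delta_*,2k]$. The hypergeometric profiles enter at each step: they give the signs of the multipliers, the explicit competitor~\eqref{eq:test}, and the limiting form that defines $\delta_*$.

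The solutions themselves are obtained by minimization, and we have no closed expression for them or for their exponents. We do not know whether each $I_k$ contains only finitely many frequencies. The constant $\delta_*$ is nonincreasing in $N$, because the sets $\Sigma_{N,s}$ are nested, and it would be of interest to compute it and to decide whether it really depends on the dimension.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\appendix

\section{Two limits for functions of the spherical Laplacian}\label{app:lim}

Here we prove Lemma~\ref{lem:lim}. We first reduce to bounded symbols. Replace $B(t)$ by $e^{-2\varepsilon t}B(t)$, and allow competitors that are only in $L^2$. This does not increase $E_{h,m}(\delta)$. It decreases $E_{h,m}(\delta)$ by at most $2\varepsilon b(\delta)$. Indeed, if $f$ is a competitor for the new problem, then $e^{-\varepsilon h^2L}f$ is a competitor for the old one, and $0\leq(1-e^{-2\varepsilon t})A(t)\leq2\varepsilon$. The same argument applies to $E(\delta)$.

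It is therefore enough to prove the lemma when $\varphi^\ev$ and $\varphi^\od$ are arbitrary continuous real functions on $[0,\infty)$ that vanish at infinity, with competitors in $L^2$. We may also approximate these functions uniformly, since a change of size $\varepsilon$ in operator norm changes each infimum by at most $\varepsilon$.

\subsection{Changing the order of the symmetry}
By the Weierstrass theorem we may assume that $\varphi^\ev$ and $\varphi^\od$ are polynomials in $(1+t)^{-1}$. The substitution $\theta\mapsto\frac{m+2}{m}\theta$ defines a unitary map $V$ from the $G_m$-invariant functions in $L^2(\Sp)$ onto the $G_{m+2}$-invariant ones. Both $V$ and its inverse preserve positivity. They also preserve parity, because for odd $m$ the antipodal map acts on $G_m$-invariant functions as the shift of $\theta$ by half a period.

The map $V$ multiplies the $\theta$-derivative by $1+2/m$ and leaves the derivatives in the orthogonal directions unchanged. The set $\{x_1=x_2=0\}$ is empty or has codimension two in $\Sp$, so it is removable for $H^1$. Let $L_m$ be the restriction of $L$ to $G_m$-invariant functions, and let $L'=V^{-1}L_{m+2}V$. Then $L_m\leq L'\leq(1+2/m)^2L_m$ in the sense of forms. Hence
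\[
(1+2/m)^{-2}(1+h^2L_m)^{-1}\leq(1+h^2L')^{-1}\leq(1+h^2L_m)^{-1}.
\]
The two resolvents are contractions and differ by at most $4/m$ in norm. A fixed polynomial of them differs by $O(1/m)$, uniformly in $h$. This proves part (a).

\subsection{Passing to the tangent plane}
Now we may assume that $\varphi^\ev(|\xi|^2)$ and $\varphi^\od(|\xi|^2)$ are the Fourier transforms of real radial functions $\kappa^\ev,\kappa^\od\in C_c^\infty(\R^d)$. Let $(\varphi,\kappa)$ be either pair, and let $T_h$ be the integral operator on $\Sp$ with kernel $h^{-d}\kappa(|x-y|/h)$. By the Funk--Hecke theorem, $T_h$ acts on the harmonics of degree $j$ as a scalar $\tau_j$. Applying it to $(y_1+iy_2)^j$ at the point $e_1$, we find
\[
\tau_j=h^{-d}\int_\Sp\kappa\big(|y-e_1|/h\big)(y_1+iy_2)^j\,dy .
\]
The substitution $y=(\sqrt{1-h^2|\zeta|^2},h\zeta)$ shows that $\tau_j-\varphi(t_j)\to0$ as $h\to0$, uniformly when $hj$ stays bounded. Moving $h^2L$ from the harmonic onto the kernel gives $t_j|\tau_j|\leq C$, so both $\tau_j$ and $\varphi(t_j)$ are small when $hj$ is large. Thus $\|T_h-\varphi(h^2L)\|\to0$, and we may replace $M_\delta$ by
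\[
\widetilde M(f)=\langle T_h^\ev f^\ev,f^\ev\rangle+\langle T_h^\od f^\od,f^\od\rangle .
\]

Suppose that $\psi$ is supported in a spherical cap of small radius $\rho$. The orthogonal projection onto the tangent plane at its centre changes distances and the surface measure by factors $1+O(\rho^2)$. Transfer $\psi$ to the tangent plane and set $g(\zeta)=h^{d/2}\psi(h\zeta)$. Since $\kappa$ is Lipschitz and compactly supported, Schur's test gives
\begin{equation}\label{eq:chart}
\Big|\langle T_h\psi,\psi\rangle-\int_{\R^d}g\,\varphi(-\Delta)g\Big|+\Big|\,\|\psi\|^2-\int_{\R^d}g^2\Big|\leq C\rho^2\|\psi\|^2,
\end{equation}
with $C$ independent of $h$ and $\rho$.

For the lower bound, take finitely many smooth even functions $\chi_i\geq0$ with $\sum\chi_i^2=1$, each supported in a pair of antipodal caps of radius $\rho$. On the support of the kernels we have $|1-\sum\chi_i(x)\chi_i(y)|\leq C_\rho h$, so that
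\[
\widetilde M(f)\geq\sum_i\widetilde M(\chi_if)-C_\rho h\|f\|^2 .
\]
For small $h$ the two caps of a pair do not interact, and they contribute equally to $\widetilde M(\chi_if)$ and to the norms of $\chi_if^\ev$ and $\chi_if^\od$. If $f\geq0$, then $|\chi_if^\od|\leq\chi_if^\ev$ on each cap. Hence~\eqref{eq:chart} and~\eqref{eq:flat} give $\widetilde M(\chi_if)\geq(E(\delta)-C\rho^2)\|\chi_if\|^2$. Summing over $i$, and letting first $h\to0$ and then $\rho\to0$, we obtain $\liminf E_{h,m}(\delta)\geq E(\delta)$.

For the upper bound, let $(g^\ev,g^\od)$ be a competitor in~\eqref{eq:flat}, which we may take with compact support. The group $G_m$ does not contain the antipodal map, so there is a point $x_0\in\Sp$ whose images under $\pm G_m$ are $2|G_m|$ distinct points. Transfer $g^\ev$ and $g^\od$ at scale $h$ to a cap of radius $O(h)$ around $x_0$. Extend them to the images of this cap as $G_m$-invariant functions, even and odd respectively. Their sum is nonnegative, and for small $h$ the caps do not interact. After normalization,~\eqref{eq:chart} gives $\limsup E_{h,m}(\delta)\leq E(\delta)$. This proves part (b).

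\end{document}
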